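\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}\numberwithin{lemma}{section}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lemma]{Definition}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Span}{span}
\newcommand{\K}{\mathrm K}
\newcommand{\E}{\mathrm E}
\newcommand{\HH}{\mathrm H}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
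\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title[Centrality of higher $\mathrm K$-functors]{Centrality of higher $\mathrm K$-functors for Chevalley groups: a Volodin space approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Steinberg group, Volodin space, unstable $\mathrm K$-theory, building}

\begin{document}

\begin{abstract}
Let $R$ be any commutative ring and $\Phi$ an irreducible root system of rank $\ell\geq2$. We prove that the Steinberg group $\St(\Phi,R)$ acts trivially on the unstable Volodin $\K$-functors $\K_n(\Phi,R)$ for all $n\leq\ell-1$, and that this bound is sharp for every $\Phi$. The cases $n=1$ and $n=2$ are the normality of the elementary subgroup and the centrality of $\K_2$. As an application, we remove the stable rank hypothesis from Suslin's comparison of the unstable $\K$-theories of Volodin and Quillen in the case of commutative rings.
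\end{abstract}

\maketitle

\section{Introduction}

This paper extends the centrality of $\K_2$ for Chevalley groups to the unstable $\K$-functors of all degrees, and determines the exact range of ranks in which the extension holds.

We begin with the background. Let $\Phi$ be a reduced irreducible root system of rank $\ell\geq2$, let $G$ be the simply connected Chevalley group scheme of type $\Phi$, and let $R$ be a commutative ring. The homomorphism $\mathrm{st}\colon\St(\Phi,R)\to G(R)$ sends the Steinberg generators $x_\alpha(a)$ to the root elements $t_\alpha(a)$. Its image is the elementary subgroup $\E(\Phi,R)$ and its kernel is $\K_2(\Phi,R)$. We put $\K_1(\Phi,R)=G(R)/\E(\Phi,R)$.

Two theorems about these objects hold with no assumptions on $R$. The first, due to A.~Suslin \cite{Su77} for $\mathrm{SL}_m$ and to G.~Taddei \cite{Ta} in general, says that $\E(\Phi,R)$ is normal if $\ell\geq2$. The second says that $\K_2(\Phi,R)$ is central if $\ell\geq3$. It was proved by W.~van der Kallen \cite{vdK} in type $\mathsf A$, by A.~Lavrenov and S.~Sinchuk \cite{Lav,Sin,LS} in types $\mathsf C$, $\mathsf D$, $\mathsf E$, and by E.~Voronetsky \cite{Vor1,Vor2} for all classical groups. The remaining type $\mathsf F_4$ was settled by Lavrenov, Sinchuk and Voronetsky in \cite{LSV}. Later Voronetsky \cite{Vor3} treated reductive groups of local isotropic rank at least $3$. By the work of M.~Wendt \cite{We}, centrality can fail for $\ell=2$.

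Volodin's construction \cite{Vol,Su82} makes these two statements the first terms of a sequence. Let $X(\Phi,R)\subseteq BG(R)$ be the union of the classifying spaces $BU(R)$, where $U$ runs over the unipotent radicals of the Borel subgroups containing the fixed maximal torus. Let $V(\Phi,R)$ be its preimage in $EG(R)$. There is a fibre sequence
\[V(\Phi,R)\to X(\Phi,R)\to BG(R),\]
and $\pi_1X(\Phi,R)=\St(\Phi,R)$. The unstable Volodin $\K$-functors are
\[\K_n(\Phi,R)=\pi_{n-1}(V(\Phi,R),1),\qquad n\geq1.\]
For $n=1,2$ this agrees with the notation above. The fundamental group $\St(\Phi,R)$ acts on all of them: on $\K_1$ by left translations, on $\K_2$ by conjugation, and on $\K_n=\pi_{n-1}X(\Phi,R)$, $n\geq3$, in the usual way. Thus normality and centrality both assert that this action is trivial. Our main result, proved in Theorems~\ref{thm:main} and~\ref{thm:sharp}, is the following.

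\begin{theorem*}
Let $\Phi$ be a reduced irreducible root system of rank $\ell\geq2$.
\begin{enumerate}
\item For every commutative ring $R$ and every $n\leq\ell-1$ the group $\St(\Phi,R)$ acts trivially on $\K_n(\Phi,R)$.
\item If $R_0$ is a domain having a non-principal ideal with two generators, for example $\mathbb Z[\sqrt{-5}]$, then $\St(\Phi,R_0[T])$ acts non-trivially on $\K_\ell(\Phi,R_0[T])$.
\end{enumerate}
\end{theorem*}

In type $\mathsf A$, triviality of the action follows from Suslin's stability theorem \cite{Su82} when $\ell$ is large compared with $n$ and the stable rank $\mathrm{sr}(R)$. We know of no earlier result for $n\geq3$ with a bound independent of $R$. Our proof treats all root systems at once and does not use the known cases $n=1,2$.

The theorem allows one to compare $\K_n$ with Quillen's unstable groups $\K_n^Q(\Phi,R)=\pi_nB\E(\Phi,R)^+$, $n\geq2$.

\begin{corollary*}
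Let $\ell\geq3$ and $X=X(\Phi,R)$. For every commutative ring $R$ there is an exact sequence
\begin{multline*}
\pi_{\ell-1}X^+\to\K^Q_{\ell-1}(\Phi,R)\to\K_{\ell-1}(\Phi,R)\to\pi_{\ell-2}X^+\to\cdots\\
\cdots\to\pi_2X^+\to\K_2^Q(\Phi,R)\to\K_2(\Phi,R)\to0.
\end{multline*}
The map $\K_n^Q(\Phi,R)\to\K_n(\Phi,R)$, $n\geq2$, is an isomorphism in the following cases:
\begin{enumerate}
\item $\Phi=\mathsf A_{m-1}$, $m\geq2n+1$, and $R$ is arbitrary;
\item $\Phi$ is arbitrary, $n\leq\ell-1$, and $R$ is a $\QQ$-algebra.
\end{enumerate}
\end{corollary*}

Suslin \cite[\S8]{Su82} proved the isomorphism in (1), for associative rings, under the additional hypothesis $m\geq\mathrm{sr}(R)+n$.

We now outline the proof. Its general plan is that of \cite{Vor1,LSV}: eliminate a root, make the Chevalley group over a local ring act, and finish by a local-global argument. In those papers the first two steps are computations with generators and relations. Here they become connectivity theorems. In place of a pro-ring we use the ring without unit $I$ formed by polynomials in positive rational powers of a variable.

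The space $X(\Phi,I)$ is a union of classifying spaces $BU_x(I)$ indexed by the points $x$ of a Euclidean space. In Section~\ref{sec:elim} we show that the points of any one open half-space suffice: their union is included in $X(\Phi,I)$ by an $(\ell-1)$-connected map. This is the main step. Its model is B.~Schulz's theorem on hemisphere complexes in spherical buildings \cite{Sch}, from which we borrow the filtration of the equator and the idea of contracting the resulting cells through other apartments. A lemma of A.~Varchenko and I.~Gelfand \cite{VG} reduces these contractions to identities in $\mathrm{SL}_2$.

In Section~\ref{sec:action} we enlarge the indexing space to the cone over the building of $G$ over a local ring. The group acts on the enlarged space, and the homotopy type does not change in our range. In Section~\ref{sec:proof} this yields the required homotopies locally, and they are patched in the usual way. The same connectivity theorem, together with C.~Soul\'e's fundamental domain \cite{So}, gives the counterexamples in degree $\ell$. The use of that domain follows Wendt's treatment of rank two.

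\section{Preliminaries}

All rings are commutative. As in \cite{LSV}, a ring not required to have a unit is called an \emph{rng}. All root systems are reduced.

\subsection{Connectivity}
We identify a simplicial set with its realization and a poset with its nerve. A map is \emph{$n$-connected} if, for all base points, it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. Every map is $(-1)$-connected. A pair is $n$-connected if its inclusion is. We use the following standard facts.
\begin{itemize}
\item[(C1)] The class of $n$-connected maps is closed under composition, homotopy cobase change and homotopy colimits. If $f$ and $gf$ are $n$-connected, so is $g$.
\item[(C2)] The pushout product of an $a$-connected map and a $b$-connected map is $(a+b+1)$-connected. For CW pairs $(Y,Y')$ and $(Z,Z')$ this product is the inclusion $Y'\times Z\cup Y\times Z'\subseteq Y\times Z$.
\item[(C3)] A fibration $p\colon Y\to Z$ induces bijections $\pi_i(Y,p^{-1}Z')\to\pi_i(Z,Z')$.
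\item[(C4)] Lifting problems of a CW pair $(Z,Z')$ of dimension $\leq n$ against an $n$-connected map are solvable up to homotopy relative to $Z'$.
\item[(C5)] A union of open cells of a simplicial complex or fan is homotopy equivalent to the poset of these cells, whose nerve is embedded in it by means of barycentres.
\end{itemize}

\subsection{Root cones and Volodin spaces}
Let $\Phi$ be a root system spanning a Euclidean space $A$ of dimension $\ell$. The root hyperplanes divide $A$ into facets. These form a poset $\cF$ with smallest element $0$, where $F\leq F'$ means $F\subseteq\overline{F'}$. For $x\in A$ let $P_x\leq G$ be the parabolic subgroup whose roots are the $\beta$ with $(\beta,x)\geq0$, and let $U_x$ be its unipotent radical. They depend only on the facet $F$ of $x$ and are also written $P_F$, $U_F$. If $F\leq F'$, then $U_F\leq U_{F'}$.

A \emph{root cone} is a convex cone $C$ that is generated by roots and contains no line; $C=0$ is allowed. Put
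\[C^\vee=\{x\mid(x,C)\geq0\},\qquad C^\circ=\{x\mid(x,C\setminus0)>0\}\neq\varnothing.\]
Let $I$ be a subrng of a ring $\Lambda$, possibly $\Lambda$ itself. The elements $t_\beta(a)$ with $\beta\in\Phi\cap C$ and $a\in I$ generate a subgroup $U_C(I)\leq G(\Lambda)$. For any fixed order of $\Phi\cap C$, each of its elements is uniquely a product $\prod t_\beta(a_\beta)$, $a_\beta\in I$. The group $U_C(I)\cap U_{C'}(I)$ corresponds to the cone generated by $\Phi\cap C\cap C'$. The group $U_x(I)$ corresponds to the cone generated by the roots positive on $x$.

Put $X=X(\Phi,I)=\bigcup_CBU_C(I)\subseteq BG(\Lambda)$. For each simplex $s$ of $X$ there is a smallest root cone $C(s)$ with $s\in BU_{C(s)}(I)$, called the \emph{support} of $s$. Then
\begin{equation}\label{eq:support}
s\in BU_x(I)\iff x\in C(s)^\circ.
\end{equation}
We also speak of the support of a unipotent element, and of the support of a point of $X$, meaning that of the smallest simplex containing it.

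For a ring $R$, the simplices of $V(\Phi,R)$ are the tuples $(g_0,\dots,g_n)$ of elements of $G(R)$ such that all $g_i^{-1}g_j$ lie in a single $U_C(R)$. The group $G(R)$ acts freely on the left with quotient $X(\Phi,R)$. Each $U_C(R)$ is presented by the Steinberg relations among its roots, and any two non-opposite roots lie in a root cone. Hence $\pi_1X(\Phi,R)=\St(\Phi,R)$ for irreducible $\Phi$ of rank $\geq2$.

\begin{lemma}\label{lem:cone}
Let $\partial BU_C(I)$ consist of the simplices whose support is strictly contained in $C$. The pair $(BU_C(I),\partial BU_C(I))$ is $(\dim C-1)$-connected.
\end{lemma}
\begin{proof}
Let $\beta_1,\dots,\beta_m$ be the roots on the extreme rays of $C$, so that $m\geq\dim C$. The coordinates at these roots define a surjective homomorphism $U_C(I)\to I^m$, and hence a fibration $BU_C(I)\to(BI)^m$. The subspace $\partial BU_C(I)$ is the preimage of the set of points with at least one coordinate at the base point. All cells outside this set have dimension $\geq m$. Apply (C3).
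\end{proof}

A \emph{system} $N$ assigns a simplicial set $N(C)$ to each root cone, so that $N(C')\subseteq N(C)$ for $C\subseteq C'$. Systems of topological spaces are replaced by their singular complexes. Put
\[N\otimes X=\bigcup_CN(C)\times BU_C(I)\subseteq N(0)\times X.\]

\begin{lemma}\label{lem:glue}
Let $N'\to N$ be a map of systems such that every $N'(C)\to N(C)$ is $(n-\dim C)$-connected, where $n\leq\infty$. Then $N'\otimes X\to N\otimes X$ is $n$-connected.
\end{lemma}
\begin{proof}
Using mapping cylinders, we may assume that $N'\subseteq N$. Choose a linear order on the root cones refining inclusion, and add the subspaces $N(C)\times BU_C(I)$ to $N'\otimes X$ in this order. Each step is a cobase change of the pushout product of $N'(C)\subseteq N(C)$ and $\partial BU_C(I)\subseteq BU_C(I)$. It is $n$-connected by Lemma~\ref{lem:cone} and (C2).
\end{proof}

\subsection{Coset posets}\label{sec:cosets}
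Let $(H_p)_{p\in\cP}$ be an increasing family of subgroups of a group $H$, indexed by a poset. Its \emph{coset poset} consists of the pairs $(p,hH_p)$, ordered by the order of $\cP$ together with inclusion of cosets. It is the homotopy colimit of the sets $H/H_p$, so its homotopy orbit space under $H$ is $\hocolim_\cP BH_p$. An $H$-map is $n$-connected if and only if the induced map of homotopy orbit spaces is.

For a subposet $\cF'\subseteq\cF$, formula \eqref{eq:support} gives
\begin{equation}\label{eq:hocolim}
\hocolim_{F\in\cF'}BU_F(I)=N\otimes X,\qquad N(C)=\{F\in\cF'\mid F\subseteq C^\circ\}.
\end{equation}
If $\cF'=\cF$, all $N(C)$ are contractible by (C5), and the projection to $X$ is a weak equivalence by Lemma~\ref{lem:glue}. Consequently $V(\Phi,R)$ is naturally and equivariantly weakly equivalent to the coset poset $\cV(R)$ of the family $(U_F(R))_{F\in\cF}$ in $G(R)$. The base point is $*=(0,\{1\})$. The generator $x_\alpha(a)$ is represented by the path
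\begin{equation}\label{eq:path}
(0,\{1\})<(F,U_F(R))>(0,\{t_\alpha(a)\}),
\end{equation}
where $F$ is any facet on which $\alpha$ is positive.

\section{Elimination of half-spaces}\label{sec:elim}

\begin{df}
A subrng $I\subseteq\Lambda$ is \emph{divisible} if for every finite $J\subseteq I$ and every $m\geq1$ there is $a\in I\cap\Lambda^\times$ such that $a^{-j}J\subseteq I$ for $1\leq j\leq m$.
\end{df}

Every ring is divisible: take $a=1$. For a ring $\Lambda_0$, the subrng $\bigoplus_{q\in\QQ_{>0}}\Lambda_0T^q$ of $\bigoplus_{q\in\QQ}\Lambda_0T^q$ is also divisible: take $a=T^\varepsilon$ with $\varepsilon$ small.

In this section $I$ is divisible and $X=X(\Phi,I)$. For $0\neq\xi\in A$ let
\[X^\xi=\{s\in X\mid\xi\notin C(s)\}=\bigcup_{(\xi,x)<0}BU_x(I).\]
For $Y\subseteq X$ we write $Y^\xi=Y\cap X^\xi$. If $\xi$ is a root, passing to $X^\xi$ discards the generators $x_\xi(a)$. So the next result is a higher version of the root elimination theorem \cite[Theorem~1]{LSV}.

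\begin{theorem}\label{thm:elim}
Let $\Phi$ be a root system of rank $\ell\geq1$, and suppose that $\xi$ is not orthogonal to any irreducible component of $\Phi$. Then the pair $(X,X^\xi)$ is $(\ell-1)$-connected.
\end{theorem}

The proof is given in \S\ref{sec:elimproof}, after two lemmas.

\subsection{Folding}
For a linear subspace $W\subseteq A$ let $X(W)$ consist of the simplices with support in $W$. It is the space $X(\Phi\cap W,I)$.

\begin{lemma}\label{lem:fold}
Let $\xi\in W$ and let $\gamma\notin W$ be a root with $(\gamma,\xi)>0$. For every map $f$ from a compact space $Z$ to $X(W)$ there is a homotopy $f_\lambda\colon Z\to X(W+\RR\gamma)$, $0\leq\lambda\leq1$, such that for all $p\in Z$:
\begin{enumerate}
\item $f_0$ is the conjugate of $f$ by an element of $t_{-\gamma}(\Lambda)$, and $C(f_0(p))\subseteq C(f(p))+\RR_{\geq0}(-\gamma)$;
\item $C(f_\lambda(p))\subseteq C(f(p))+\RR\gamma$; in particular, $f_\lambda(p)\in X^\xi$ if $f(p)\in X^\xi$;
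\item $f_1(p)\in X^\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $f$ lies in a finite simplicial subset of $X(W)$. Let $s$ be one of its simplices, and let $\Sigma$ be the set of roots in $C(s)+\RR\gamma$ other than $\pm\gamma$. Since $\gamma\notin W$, there is $x\in C(s)^\circ$ orthogonal to $\gamma$, and all roots of $\Sigma$ are positive on $x$. So $\Sigma$ and $\Sigma\cup\{\gamma\}$ generate root cones, and $t_{\pm\gamma}(\Lambda)$ normalize the group $U_\Sigma(\Lambda)$ of the first of them.

Conjugate $s$ by $t_{-\gamma}(-a^{-1})$, where $a\in I\cap\Lambda^\times$. By the commutator formula, the coordinates of the resulting simplex $s'$ are polynomials in $a^{-1}$ whose coefficients belong to $I$ and do not depend on $a$. By divisibility we may choose $a$ so that $s'\in BU_\Sigma(I)$ for all the simplices $s$ under consideration. This defines $f_0$. The inclusion in (1) holds because $s$ and $t_{-\gamma}(-a^{-1})$ both have support in the root cone $C(s)+\RR_{\geq0}(-\gamma)$.

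Now apply to $f_0$ the standard simplicial homotopy from the identity of $BG(\Lambda)$ to conjugation by $t_\gamma(a)$. It moves $s'$ inside the classifying space of the group generated by $U_\Sigma(I)$ and $t_\gamma(I)$. Thus it stays in $X$ and satisfies the inclusion in (2). The last claim of (2) follows from $(C(s)+\RR\gamma)\cap W=C(s)$.

Finally, $t_\gamma(a)t_{-\gamma}(-a^{-1})=w_\gamma(a)t_\gamma(-a)$, where $w_\gamma(a)$ represents the reflection $\sigma_\gamma$. Hence $f_1(p)$ has support in $\sigma_\gamma(W+\RR_{\geq0}\gamma)$. This set does not contain $\xi$, because $\sigma_\gamma\xi=\xi-n\gamma$ with $n>0$.
\end{proof}

\subsection{The equator}
Assume that $\xi$ is as in Theorem~\ref{thm:elim}. Let $\Sph$ be the unit sphere of $A$, triangulated by the facets, and let $\BB$ be the unit ball, triangulated as a cone over $\Sph$. The \emph{equator} is the union of the simplices of $\Sph$ contained in $\xi^\perp$. A point $x\in\Sph$ lies in it if and only if $\xi\in\Span\Phi_x$, where $\Phi_x=\Phi\cap x^\perp$. In this case let $\Psi(x)$ be the union of the irreducible components of $\Phi_x$ not orthogonal to $\xi$.

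Fix a subsystem $\Psi$ of this form. Then $\xi\in\Span\Psi$ and $\Psi=\Phi\cap\Span\Psi$, and $r=\rk\Psi$ satisfies $1\leq r\leq\ell-1$. Put
\[L=\Psi^\perp,\qquad e=\dim L=\ell-r,\qquad\Gamma=\{\gamma\in\Phi\setminus\Psi\mid\gamma\not\perp\Psi\}.\]
A \emph{region} of $\Psi$ is a connected component of $L\setminus\bigcup_{\gamma\in\Gamma}\gamma^\perp$. An \emph{orthant} is a set
\[\Theta=\{x\in L\mid(\gamma_j,x)<0\text{ for }j=1,\dots,e\},\]
where $\gamma_1,\dots,\gamma_e\in\Gamma$ form a basis of $A$ modulo $\Span\Psi$. For a region or an orthant $c$ we put $\hat c=\bar c\cap\Sph$.

\begin{lemma}\label{lem:equator}
\begin{enumerate}
\item If $x\in L\cap\Sph$ lies in a region, then $\Psi(x)=\Psi$. Otherwise $\rk\Psi(x)>r$.
\item Every orthant can be defined by roots satisfying $(\gamma_j,\xi)>0$.
\item Regions have closures containing no line. If $e\leq2$, every region is an orthant. In general, off the hyperplanes $\gamma^\perp$, $\gamma\in\Gamma$, the indicator function of a region is an integer combination of indicator functions of orthants.
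\item Let $c$ be a region and $C$ a root cone with $c\not\subseteq C^\vee$. Then the inclusion $\partial\hat c\cap C^\vee\subseteq\hat c\cap C^\vee$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We always have $\Psi\subseteq\Psi(x)$. If no root of $\Gamma$ vanishes at $x$, then $\Phi_x\setminus\Psi$ is orthogonal to $\Psi$, and hence to $\xi$. If $\gamma\in\Gamma$ vanishes at $x$, then $\gamma\in\Psi(x)$.

(2) Let $\gamma\in\Gamma$. The roots $w\gamma$, $w\in W(\Psi)$, lie in $\Gamma$ and define the same linear form on $L$. Their sum is orthogonal to $\Psi$, so the numbers $(w\gamma,\xi)$ add up to zero. They are not all zero, since the orbit $W(\Psi)\xi$ spans $\Span\Psi$. So one of them is positive.

(3) Let $A'=\Span(\Psi\cup\Gamma)$ and let $\delta\notin A'$ be a root. Then $\delta\perp\Psi$, so the reflection in $\delta$ preserves $\Gamma$. As $\delta\notin A'$, this forces $\delta\perp\Gamma$. Thus the roots outside $A'$ form a union of components of $\Phi$ orthogonal to $\xi$, and there are none. Therefore $\Gamma$ spans the dual of $L$, which proves the first two claims.

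The third is due to Varchenko and Gelfand \cite{VG}; here is the argument. Let $\chi_\gamma$ be the indicator of $\{(\gamma,x)<0\}$, so that $\chi_{-\gamma}=1-\chi_\gamma$. The indicator of a region is a product of such functions. Suppose that $\gamma_1,\dots,\gamma_m$ are linearly dependent on $L$. For suitable signs, a non-trivial non-negative combination of the $\pm\gamma_i$ vanishes on $L$, whence $\prod\chi_{\pm\gamma_i}=0$. Expanding this expresses $\prod\chi_{\gamma_i}$ through shorter products. So only independent families are needed, and these can be completed to bases using $1=\chi_\gamma+\chi_{-\gamma}$.

(4) First we show that $c$ is the open star of a facet in $L$. Choose $x\in c$ and a base $\Pi$ of $\Phi$ for which $x$ is dominant. Then $\Pi\cap\Psi$ is a base of $\Psi$. Let $\Pi'$ be the set of simple roots orthogonal to $\Psi$, and let $\Psi'$ be the subsystem with base $\Pi'$. The remaining simple roots belong to $\Gamma$ and are positive on $c$. Let $F_0\subseteq L$ be the dominant facet on which exactly the roots of $\Psi\cup\Psi'$ vanish. It is a face of the facet of $x$.

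No root of $\Gamma$ vanishes on the open star of $F_0$ in $L$, so this star is contained in $c$. Conversely, $W(\Psi')$ preserves $L$ and $\Gamma$ and fixes $F_0$, so it preserves $c$. Any $y\in c$ can be moved by $W(\Psi')$ to a point of $c$ that is dominant for $\Pi'$. Such a point is dominant for $\Pi$ and lies in the star of $F_0$. Hence so does $y$.

Let $\sigma$ be the closed simplex $\overline{F_0}\cap\Sph$. We have shown that $\hat c=\sigma*\mathrm{Lk}$ and $\partial\hat c=\partial\sigma*\mathrm{Lk}$, where $\mathrm{Lk}$ is a copy of the Coxeter complex of $\Psi'$.

If $c\cap C^\vee=\varnothing$, the two sets in (4) coincide. Otherwise $F_0\subseteq C^\vee$, because $C^\vee$ is a closed union of facets. So every root of $C$ outside $\Psi'$ is non-negative on $\hat c$. Since $c\not\subseteq C^\vee$, the set $C\cap\Psi'$ is not empty. The two sets in (4) are then $\partial\sigma*\mathrm{Lk}_C$ and $\sigma*\mathrm{Lk}_C$, where $\mathrm{Lk}_C\subseteq\mathrm{Lk}$ is the subcomplex on which the roots of $C\cap\Psi'$ are non-negative. It corresponds to a closed convex cone in $\Span\Psi'$ which has interior points and is not the whole space. Hence $\mathrm{Lk}_C$ is contractible, and so are both joins.
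\end{proof}

\subsection{Proof of Theorem~\ref{thm:elim}}\label{sec:elimproof}
We use induction on $\ell$. For $1\leq r\leq\ell$ let $\Sigma_r$ be the set of points $x$ of the equator with $\rk\Psi(x)\geq r$. By Lemma~\ref{lem:equator}(1) it is a subcomplex of $\Sph$, and $\Sigma_r\setminus\Sigma_{r+1}$ is the disjoint union of the sets $c\cap\Sph$, where $c$ runs over the regions of all $\Psi$ of rank $r$. Define
\[M_r=N_r\otimes X\subseteq\BB\times X,\qquad N_r(C)=\begin{cases}\BB&\text{if }\xi\notin C,\\ \Sigma_r\cap C^\vee&\text{if }\xi\in C.\end{cases}\]
These spaces are connected and decrease with $r$. Since $\Sigma_\ell=\varnothing$, we have $M_\ell=\BB\times X^\xi$. So it suffices to show, by induction on $r$, that $(\BB\times X,M_r)$ is $(\ell-1)$-connected.

\smallskip
\emph{Step 1: the case $r=1$.}
Let $\xi\in C$. The cone $C^\vee\cap\xi^\perp$ is a face of $C^\vee$, hence a union of facets, and $N_1(C)$ is its intersection with $\Sph$. This intersection is contractible unless the cone is a linear subspace, say of dimension $d$. In that case the orthogonal complement of the subspace is $C+\RR\xi\subseteq\Span C$, so $\dim C\geq\ell-d$, while $(\BB,N_1(C))$ is $(d-1)$-connected. Lemma~\ref{lem:glue} with $n=\ell-1$ gives the claim.

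\smallskip
\emph{Step 2: reduction to cells.}
Assume the claim for some $r<\ell$. For a region $c$ of a subsystem $\Psi$ of rank $r$, let $X_c$ consist of the simplices $s$ with $c\subseteq C(s)^\vee$. By Lemmas~\ref{lem:equator}(4) and~\ref{lem:glue}, the inclusion
\[M_{r+1}\cup\bigcup_c\hat c\times X_c\subseteq M_r\]
is a weak equivalence. The left side is obtained from $M_{r+1}$ by attaching each $\hat c\times X_c$ along $\partial\hat c\times X_c\cup\hat c\times X_c^\xi$. Here $\hat c$ is a disc of dimension $e-1$.

A root is non-negative on $c$ if and only if it lies in $\Psi$ or is positive on $c$. Let $U_c$ be the unipotent group of the roots positive on $c$, and put $X_\Psi=X(\Span\Psi)$. Then $X_c$ is the union of the spaces $B(U_c(I)\rtimes U_C(I))$ over the root cones $C\subseteq\Span\Psi$. So the Levi projection is a fibration $X_c\to X_\Psi$ with fibre $BU_c(I)$, and the inclusion $X_\Psi\subseteq X_c$ is a section. It replaces $C(s)$ by $C(s)\cap\Span\Psi$, so the preimage of $X_\Psi^\xi$ is $X_c^\xi$. By (C3),
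\begin{equation}\label{eq:levi}
\pi_i(X_c,X_c^\xi)\cong\pi_i(X_\Psi,X_\Psi^\xi).
\end{equation}
Both pairs are $(r-1)$-connected by the induction on $\ell$. Therefore, attaching to $X_c^\xi$ one $r$-cell for each based map
\[z\colon(\DD^r,\partial\DD^r)\to(X_\Psi,X_\Psi^\xi)\]
gives a space with an $r$-connected map to $X_c$.

Let $M'$ be obtained from $M_{r+1}$ by attaching the $(\ell-1)$-cells
\[\hat c\times z\colon\hat c\times\DD^r\to\BB\times X\]
for all $\Psi$, $c$ and $z$. By (C2), the map $M'\to M_r$ is $((e-2)+r+1)$-connected, that is, $(\ell-1)$-connected. Hence so is $M'\to\BB\times X$. In particular,
\begin{equation}\label{eq:almost}
(\BB\times X,M_{r+1})\text{ is }(\ell-2)\text{-connected}.
\end{equation}

Call a map of a disc to $\BB\times X$ \emph{compressible} if it is homotopic, relative to the boundary, to a map into $M_{r+1}$. It remains to prove that all $\hat c\times z$ are compressible. Indeed, then $M'\to\BB\times X$ factors up to homotopy through a retraction $M'\to M_{r+1}$. So $M_{r+1}\to\BB\times X$ is surjective on $\pi_{\ell-1}$, which together with \eqref{eq:almost} is the claim for $r+1$.

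\smallskip
\emph{Step 3: orthants.}
Fix $\Psi$ and $z$. Let $\Theta$ be an orthant, defined by roots $\gamma_j$ with $(\gamma_j,\xi)>0$. Apply Lemma~\ref{lem:fold} to $z$ with $W=\Span\Psi$ and $\gamma=\gamma_1$. Then apply it to the resulting map on $\DD^r\times[0,1]$ with $W=\Span(\Psi,\gamma_1)$ and $\gamma=\gamma_2$, and so on. We obtain $f\colon\DD^r\times[0,1]^e\to X$ such that:
\begin{itemize}
\item[(i)] $z'=f(-,0)$ is the conjugate of $z$ by a product of elements of the groups $t_{-\gamma_j}(\Lambda)$;
\item[(ii)] $C(f(p,\lambda))\subseteq\Span\Psi+\sum_j\RR_{\geq0}(-\gamma_j)+\sum_{\lambda_j>0}\RR\gamma_j$;
\item[(iii)] $f(p,\lambda)\in X^\xi$ if $p\in\partial\DD^r$ or some $\lambda_j=1$.
\end{itemize}
If $c\subseteq\Theta$ is a region, the conjugating element in (i) lies in $U_c(\Lambda)$. So $z'$ takes values in $X_c$ and projects to $z$. By \eqref{eq:levi},
\begin{equation}\label{eq:same}
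[z']=[z]\text{ in }\pi_r(X_c,X_c^\xi)\text{ for every region }c\subseteq\Theta.
\end{equation}

We claim that $\hat\Theta\times z'$ is compressible. For $\mu\in[0,1]^e$, take the vector $x\in L$ with $(\gamma_j,x)=-\mu_j$ and rescale it to length $\max_j\mu_j$. This defines a homeomorphism $\rho\colon[0,1]^e\to\BB\cap\overline\Theta$. For $\nu\in[-1,1]^e$ put $\nu_j^\pm=\max(\pm\nu_j,0)$, and consider the map of an $\ell$-ball
\[h\colon\DD^r\times[-1,1]^e\to\BB\times X,\qquad h(p,\nu)=(\rho(\nu^-),f(p,\nu^+)).\]
By (ii), we always have $\rho(\nu^-)\in C(f(p,\nu^+))^\vee$.

Let $(p,\nu)$ be a boundary point. If $p\in\partial\DD^r$ or some $\nu_j=1$, then $h(p,\nu)\in\BB\times X^\xi$ by (iii). If some $\nu_j=-1$ and some $\nu_i\geq0$, then $\rho(\nu^-)\in\Sph\cap L\cap\gamma_i^\perp\subseteq\Sigma_{r+1}$. In both cases $h(p,\nu)\in M_{r+1}$. The remaining boundary points form the interior of the disc
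\[\DD^r\times\{\nu\in[-1,0]^e\mid\min\nolimits_j\nu_j=-1\},\]
on which $h$ is $\hat\Theta\times z'$. Pushing this disc across the ball onto the complementary disc of the boundary sphere proves the claim.

If $e\leq2$, every region $c$ is an orthant. By \eqref{eq:same}, the maps $\hat c\times z$ and $\hat c\times z'$ are homotopic through maps sending the boundary into $M_{r+1}$. So $\hat c\times z$ is compressible.

\smallskip
\emph{Step 4: general regions.}
Let $e\geq3$, so that $\ell\geq4$. By \eqref{eq:almost}, the preimage $\widetilde M$ of $M_{r+1}$ in $\BB\times\widetilde X$ is simply connected, where $\widetilde X$ is the universal cover. By the Hurewicz theorem, a map of an $(\ell-1)$-disc with boundary in $M_{r+1}$ is compressible if and only if its lift has zero class in $\HH_{\ell-1}(\BB\times\widetilde X,\widetilde M)$.

Lift all based maps so that the base point goes to a fixed vertex of $\widetilde X$, and orient all $\hat c$ and $\hat\Theta$ by a fixed orientation of $L$. The walls between regions lie in $\Sigma_{r+1}$. Hence \eqref{eq:same} and Step 3 give, for every orthant $\Theta$,
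\[\sum_{c\subseteq\Theta}[\hat c\times z]=\sum_{c\subseteq\Theta}[\hat c\times z']=[\hat\Theta\times z']=0.\]
By Lemma~\ref{lem:equator}(3), every $[\hat c\times z]$ is an integer combination of such sums, and so it vanishes. \qed

\subsection{Elimination of cones}

\begin{corollary}\label{cor:cones}
Let $\Phi$ be irreducible, let $C\neq0$ be a root cone, and let $\Omega$ be $C^\circ$ or $C^\vee$. Then the map
\[\hocolim_{F\not\subseteq\Omega}BU_F(I)\to\hocolim_{F\in\cF}BU_F(I)\]
is $(\ell-1)$-connected.
\end{corollary}
\begin{proof}
By \eqref{eq:hocolim}, (C5) and Lemma~\ref{lem:glue}, we must show that $N\otimes X\to X$ is $(\ell-1)$-connected for the system $N(D)=D^\circ\setminus\Omega$. We may replace $N$ by any weakly equivalent system. The inclusion $D^\circ\setminus C^\vee\subseteq D^\circ\setminus C^\circ$ is a homotopy equivalence, as one sees by moving each point slightly in a fixed direction from $-C^\circ$. So we may take $\Omega=C^\vee$.

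Let $Q$ be a polytope that is a cross-section of $C$. The open subset
\[\{(\xi,x)\in Q\times D^\circ\mid(\xi,x)<0\}\]
of $Q\times D^\circ$ projects onto $D^\circ\setminus C^\vee$ and onto $Q\setminus D$. Both projections have convex fibres, so they have sections given by partitions of unity and are homotopy equivalences. Thus we may take $N(D)=Q\setminus D$.

Triangulate $Q$ so that all $Q\cap D$ are subcomplexes, and replace $Q\setminus D$ by the poset of its open simplices. Then $N\otimes X$ becomes $\hocolim_qX^{\xi_q}$, where $q$ runs over the simplices of $Q$ and $\xi_q$ is the barycentre of $q$. By Theorem~\ref{thm:elim} and (C1), its map to $\hocolim_qX=Q\times X\simeq X$ is $(\ell-1)$-connected.
\end{proof}

\section{The action of the local Chevalley group}\label{sec:action}

From now on $\Phi$ is irreducible of rank $\ell\geq2$. Fix opposite chambers $F_\pm\in\cF$ and put $U^+=U_{F_+}$. In this section $\cO$ is a local ring with residue field $k$, and $R\to\cO$ is a ring homomorphism. We let $I$ be a divisible subrng and $\cO$-submodule of some $\cO$-algebra. Let $G(I)$ be the kernel of $G(\cO\ltimes I)\to G(\cO)$. Since $G$ is affine, $G(R\ltimes I)=G(I)\rtimes G(R)$, where $G(R)$ acts through $G(\cO)$.

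Conjugation by $G(\cO)$ does not preserve the family of subgroups $U_F(I)\leq G(I)$, so we enlarge it. Let $\cB$ be the poset of pairs $(F,gP_F(\cO))$ with $F\leq F_+$ and $g\in G(\cO)$, where $(F,gP_F(\cO))\leq(F',gP_{F'}(\cO))$ for $F\leq F'$. It has a smallest element $0$. For a facet $F=wF_1$ with $F_1\leq F_+$, put
\[g\cdot F=(F_1,gn_wP_{F_1}(\cO)),\]
where $n_w\in G(\mathbb Z)$ represents $w$. The map $F\mapsto g\cdot F$ embeds $\cF$ onto a downward closed subset of $\cB$, and the stabilizer of $1\cdot F$ is $P_F(\cO)$. This stabilizer normalizes $U_F(I)$. So the formula $U_{g\cdot F}(I)=gU_F(I)g^{-1}$ defines an increasing family of subgroups of $G(I)$ indexed by $\cB$.

For a poset $\cP$ with a monotone map to $\cB$, let $\cV_\cP$ be the coset poset in $G(I)$ of the induced family. The group $G(\cO)$ acts on $\cV_\cB$ by
\[g(p,hU_p(I))=(gp,\,ghg^{-1}U_{gp}(I)).\]
The poset $\cV(R)$ maps to $\cB$ by $(F,gU_F(R))\mapsto g\cdot F$, and it contains $\cF$ as the set of pairs $(F,U_F(R))$. The decomposition $U_F(R\ltimes I)=U_F(I)\rtimes U_F(R)$ gives
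\begin{equation}\label{eq:semidirect}
\cV(R\ltimes I)=\cV_{\cV(R)}.
\end{equation}
We denote the resulting $G(I)$-equivariant map by $\psi\colon\cV(R\ltimes I)\to\cV_\cB$.

\begin{lemma}\label{lem:label}
Let $\cU$ be the set of elements of $\bigcup_CU_C(\cO)$ whose reduction lies in $U^+(k)$. Every $p\in\cB$ equals $u\cdot F$ for a unique $F\in\cF$ and a unique $u\in\cU\cap U_{-F}(\cO)$.
\end{lemma}
\begin{proof}
By the Bruhat decomposition, the reduction of $p$ lies in $U^+(k)\cdot F$ for exactly one $F$, and it equals $\bar u\cdot F$ with $\bar u\in U^+(k)\cap U_{-F}(k)$. Write $p=g\cdot F$. The reduction of $g$ lies in $\bar uP_F(k)$. The product map $U_{-F}\times P_F\to G$ is an open immersion and $\cO$ is local, so $g\in uP_F(\cO)$ for a unique $u\in U_{-F}(\cO)$. This $u$ lifts $\bar u$.
\end{proof}

\begin{theorem}\label{thm:building}
The map $\cV_\cF\to\cV_\cP$ is $(\ell-1)$-connected in each of the following cases.
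\begin{itemize}
\item[(a)] $\cP=\cB$.
\item[(b)] $\cP=\{(F,uU_F(R))\mid F\in\cF,\ u\in U_{F_1}(R)\}\subseteq\cV(R)$, for a fixed facet $F_1$.
\item[(c)] $\cO=k$ and $\cP=\cB\setminus\{u_0\cdot F_-\}$, where $u_0\in U^+(k)$ has non-zero coordinates at all simple roots.
\end{itemize}
\end{theorem}
\begin{proof}
In case (a) take $\cU$ from Lemma~\ref{lem:label}, and put $\Omega(u)=-C(u)^\circ$. In case (b) take $\cU=U_{F_1}(R)$, put $\Omega(u)=-C(u)^\vee$, and write $u\cdot F$ for $(F,uU_F(R))$. In both cases the following holds.
\begin{itemize}
\item[(i)] Every element of $\cP$ is uniquely $u\cdot F$ with $u\in\cU$ and $F\subseteq\Omega(u)$. Call this $u$ its \emph{label}.
\item[(ii)] If $u\in\cU$ and $F\not\subseteq\Omega(u)$, the label of $u\cdot F$ has support strictly contained in $C(u)$.
\item[(iii)] Every chain of $\cP$ lies in $u\cdot\cF$, where $u$ is the label of its largest element in case (a), and of its smallest element in case (b).
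\end{itemize}
Indeed, with $C=C(u)$, factor $u=u'u''$ according to
\[U_C=(U_C\cap U_{-F})(U_C\cap P_F)\ \text{ in (a)},\qquad U_C=(U_C\cap P_{-F})(U_C\cap U_F)\ \text{ in (b)}.\]
Then $u\cdot F=u'\cdot F$, $F\subseteq\Omega(u')$ and $C(u')\subseteq C(u)$. Also $u'\in\cU$, because the factorization is unique and commutes with reduction. This proves (ii) and the existence in (i). Uniqueness follows from Lemma~\ref{lem:label} in (a) and from $P_{-F}\cap U_F=1$ in (b). Property (iii) is immediate from the definitions of the orders.

Choose a linear order on the root cones refining inclusion, and filter $\cP$ by the supports of the labels. The first term, corresponding to $u=1$, is $\cF$. By (i)--(iii), the step corresponding to $C\neq0$ attaches to the nerve one copy of $u\cdot\cF$ along $u\cdot\{F\mid F\not\subseteq\Omega(u)\}$ for each $u\in\cU$ with support $C$.

The filtration of $\cV_\cP$ by preimages has the same description. Conjugation by $u$ identifies each attached pair with $(\cV_\cF,\cV_{\{F\not\subseteq\Omega(u)\}})$. This pair is $(\ell-1)$-connected by \S\ref{sec:cosets} and Corollary~\ref{cor:cones} applied to $-C$. Cases (a) and (b) now follow from (C1).

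In case (c) the support of $u_0$ is generated by all positive roots, so it is the largest support that occurs in (a), and $\Omega(u_0)=F_-$. We repeat the proof of (a), omitting the copy $u_0\cdot\cF$ in the last step.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Triviality of the action}
Let $Z$ be a finite CW complex and $f\colon Z\to\cV(R)$ a map. Let $Z_0\subseteq Z$ be either empty or a vertex with $f(Z_0)=*$. We say that $x\in\St(\Phi,R)$ \emph{fixes} $f$ if there is a homotopy from $f$ to $\mathrm{st}(x)f$ under which $Z_0$ traces a path representing $x$. The elements fixing $f$ form a subgroup, and the property is preserved by ring homomorphisms. For a based sphere it means exactly that $x$ fixes its homotopy class.

\begin{prop}\label{prop:local}
In the setting of Section~\ref{sec:action}, suppose that $\dim Z\leq\ell-2$. Then for all $\alpha\in\Phi$ and $a\in I$ the element $x_\alpha(a)$ fixes the composite $Z\xrightarrow{f}\cV(R)\subseteq\cV(R\ltimes I)$.
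\end{prop}
\begin{proof}
For $v\in\cV(R)$ let $\cP_v\subseteq\cV(R)$ consist of the elements whose coset meets the coset of $v$. These posets increase with $v$. Each of them is a $G(R)$-translate of a poset from Theorem~\ref{thm:building}(b). By parts (a) and (b) of that theorem, (C1) and equivariance, every map $\cV_{\cP_v}\to\cV_\cB$ is $(\ell-1)$-connected.

Using \eqref{eq:semidirect}, put
\[\cW=\{(v,v')\in\cV(R)\times\cV(R\ltimes I)\mid v'\in\cV_{\cP_v}\},\]
\[\varphi\colon\cW\to\cV(R)\times\cV_\cB,\qquad\varphi(v,v')=(v,\psi(v')).\]
By Thomason's theorem \cite{Tho}, $\varphi$ is equivalent to the homotopy colimit over $v$ of the maps $\cV_{\cP_v}\to\cV_\cB$. So it is $(\ell-1)$-connected.

Let $h=t_\alpha(a)\in G(I)$. Since $v\in\cP_v$, we have maps $f_0=(f,f)$ and $f_1=(f,hf)$ from $Z$ to $\cW$. There is also a path $\omega$ in $\cW$ whose first coordinate is constant at $*$ and whose second coordinate is the path \eqref{eq:path} over $R\ltimes I$.

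For $g\in G(I)$ the subposet $\cB_g=\{(p,gU_p(I))\mid p\in\cB\}$ of $\cV_\cB$ has a smallest element, so it is contractible. The map $\psi f$ takes values in $\cB_1$, and $\psi(hf)$ takes values in $\cB_h$. The second coordinate of $\varphi\omega$ runs first in $\cB_1$ and then in $\cB_h$, passing through their common point $(1\cdot F,U_F(I))$. Contracting both maps to this point, we get a homotopy from $\varphi f_0$ to $\varphi f_1$, constant in the first coordinate, under which $Z_0$ traces $\varphi\omega$.

As $\dim(Z\times[0,1])\leq\ell-1$, by (C4) there is a homotopy from $f_0$ to $f_1$ in $\cW$ under which $Z_0$ traces $\omega$. Its second coordinate is the required homotopy.
\end{proof}

\begin{theorem}\label{thm:main}
Let $R$ be a commutative ring. If $Z$ is a finite complex of dimension $\leq\ell-2$, then $\St(\Phi,R)$ fixes every map $f\colon Z\to\cV(R)$. In particular, it acts trivially on $\K_n(\Phi,R)$ for $n\leq\ell-1$ and on $\HH_i(V(\Phi,R))$ for $i\leq\ell-2$.
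\end{theorem}
\begin{proof}
For $\alpha\in\Phi$ the set
\[J_\alpha=\{a\in R\mid x_\alpha(ab)\text{ fixes }f\text{ for all }b\in R\}\]
is an ideal. It suffices to show that it lies in no maximal ideal $\mathfrak m$. Take
\[\cO=R_{\mathfrak m},\qquad I=\bigoplus_{q\in\QQ_{>0}}\cO[Y]T^q.\]
By Proposition~\ref{prop:local}, $x_\alpha(YT)$ fixes $f$ over $R\ltimes I$, and hence over $R[Y]\ltimes I$.

The last ring is the directed union of the rings $R[Y]\ltimes T^{1/m}\cO[Y][T^{1/m}]$. Each of these is the filtered colimit of copies of $R[Y,T']$ indexed by $s\in R\setminus\mathfrak m$. The copy with index $s$ maps to it by $T'\mapsto s^{-1}T^{1/m}$, and to the copy with index $ss'$ by $T'\mapsto s'T'$. The element $YT$ comes from $Y(sT')^m$.

The functor $\cV$ commutes with filtered colimits of rings, and $Z$ is finite. So for some $m$ and $s$ the element $x_\alpha(Y(sT')^m)$ fixes $f$ over $R[Y,T']$. Substituting $T'=1$ and $Y=b\in R$ shows that $s^m\in J_\alpha\setminus\mathfrak m$.

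For the last assertion take $Z$ to be a point, a based sphere, or a finite subcomplex carrying a given cycle.
\end{proof}

\subsection{Sharpness}
In this subsection $\cO=k$ is a field and $I=\bigoplus_{q\in\QQ_{>0}}kT^q$. We use Soul\'e's theorem \cite[Theorem~1 and \S1.1]{So} in the following form. Identify $A$ with the standard apartment of the Bruhat--Tits building $\mathcal I$ of $G$ over $k((T^{-1}))$. Then $\overline{F_+}$ is a strict fundamental domain for $G(k[T])$. The stabilizer of $x\in\overline{F_+}$ is generated by the $k$-points of the torus and the elements $t_\beta(a)$ with $0\neq a\in k[T]$ and $\deg a\leq(\beta,x)$.

\begin{lemma}\label{lem:soule}
The poset $\cV_\cB$ is contractible.
\end{lemma}
\begin{proof}
The definition of $\cV_\cB$ makes sense for $Tk[T]$ in place of $I$, and $I$ is a directed union of copies of this rng. So we replace $I$ by $Tk[T]$.

The set $\mathcal C=G(k)A\subseteq\mathcal I$ is a cone whose cells are indexed by $\cB$. It is convex, since any two cells lie in one apartment $gA$, $g\in G(k)$. By Soul\'e's theorem it is a strict fundamental domain for $G(I)$. Moreover, if $x$ lies in the cell $p$, then the stabilizers in $G(I)$ of the points $mx$, $m=1,2,\dots$, increase with $m$ and have union $U_p(I)$.

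Cover $\mathcal I$ by the subcomplexes $h\mathcal C$ and $\cV_\cB$ by the subcomplexes $\cB_h$, where $h\in G(I)$. Given $h_0,\dots,h_n$, let $\mathcal C'\subseteq\mathcal C$ be the convex set of points fixed by all $h_0^{-1}h_i$. Then $\bigcap h_i\mathcal C=h_0\mathcal C'$. On the other hand, $\bigcap\cB_{h_i}$ is isomorphic to the poset of those $p$ for which $U_p(I)$ contains all $h_0^{-1}h_i$. These cells fill the convex set $\bigcup_m\frac1m\mathcal C'$. So the two intersections are both empty or both contractible. By the nerve theorem $\cV_\cB\simeq\mathcal I$, and $\mathcal I$ is contractible.
\end{proof}

\begin{theorem}\label{thm:sharp}
Let $R_0$ be a domain with a non-principal ideal $(a_1,a_2)$. Then $\St(\Phi,R_0[T])$ acts non-trivially on $\K_\ell(\Phi,R_0[T])$.
\end{theorem}
\begin{proof}
Let $k$ be the fraction field of $R_0$, and let $\kappa=a_1/a_2$. With $\alpha_1,\dots,\alpha_\ell$ the simple roots, put
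\[u_1=t_{\alpha_2}(1)\cdots t_{\alpha_\ell}(1),\qquad u_0=u_1t_{\alpha_1}(\kappa),\qquad p_0=u_0\cdot F_-,\qquad\cP=\cB\setminus\{p_0\}.\]

We first check that $\cV(R_0)\to\cB$ takes values in $\cP$. Otherwise $p_0=g\cdot F_-$ for some $g\in G(R_0)$. Consider an admissible lattice in the irreducible representation with lowest weight $-\varpi_1$, and let $v$ generate its lowest weight space. Then $P_{F_-}(k)$ preserves the line $kv$, and $t_{\alpha_1}(\kappa)v=v+\kappa v'$, where $v,v'$ are part of a basis of the lattice. So the vector $u_1^{-1}gv$, which is unimodular over $R_0$, equals $d(v+\kappa v')$ for some $d$. Hence $R_0+\kappa R_0=d^{-1}R_0$, contradicting the choice of $a_1,a_2$. We therefore have maps
\[\cV_\cF\to\cV(R_0\ltimes I)\xrightarrow{\ \psi\ }\cV_\cP.\]
Their composite is surjective on $\pi_{\ell-1}$ by Theorem~\ref{thm:building}(c).

Next we find a sphere in $\cV_\cP$ that is moved by a root element. Put $H=U_{p_0}(I)$. The poset $\cV_\cB$ is obtained from $\cV_\cP$ by adding the maximal elements $(p_0,hH)$. If $\mathrm{Lk}_{hH}$ denotes the set of elements strictly below $(p_0,hH)$, then Lemma~\ref{lem:soule} gives
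\begin{equation}\label{eq:induced}
\HH_{\ell-1}(\cV_\cP)\cong\HH_\ell(\cV_\cB,\cV_\cP)\cong\bigoplus_{hH\in G(I)/H}\HH_{\ell-1}(\mathrm{Lk}_{hH}).
\end{equation}
The group $G(I)$ permutes the summands as it permutes the cosets.

Let $\theta$ be the highest root. As $\Phi$ is irreducible, $-\theta$ is positive on every non-zero face of $F_-$. So $h_0=u_0t_{-\theta}(T)u_0^{-1}$ lies in $U_p(I)$ whenever $0<p\leq p_0$. The elements
\[(0,\{1\}),\qquad(0,\{h_0\}),\qquad(p,U_p(I))\ \text{ for }0<p<p_0\]
form a based sphere $\zeta\subseteq\mathrm{Lk}_H$ of dimension $\ell-1$, namely the suspension of the boundary of an $(\ell-1)$-simplex. Since $\dim\mathrm{Lk}_H=\ell-1$, its class is a non-zero element of the summand of \eqref{eq:induced} indexed by $H$. As $H=u_0U_{F_-}(I)u_0^{-1}$ meets $U^+(I)$ trivially, $t_\theta(T)\notin H$. So $t_\theta(T)$ moves the homology class of $\zeta$.

Lift $\zeta$ to a class $\zeta'\in\pi_{\ell-1}\cV(R_0\ltimes I)$. Since $\psi$ is equivariant, $x_\theta(T)$ does not fix $\zeta'$. As in the proof of Theorem~\ref{thm:main}, both $\zeta'$ and $T$ come from a polynomial ring $R_0[T']$ mapping to $R_0\ltimes I$. The action over that ring is therefore non-trivial.
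\end{proof}

\subsection{Comparison with Quillen's groups}
We now prove the corollary from the introduction. Let $\ell\geq3$ and $X=X(\Phi,R)$. The group $\St(\Phi,R)$ is perfect \cite{St}, so $X^+$ and $B\E(\Phi,R)^+$ are simply connected.

\begin{lemma}\label{lem:acyclic}
If $R$ is a $\QQ$-algebra, then $\widetilde\HH_i(X)=0$ for $i\leq\ell-1$.
\end{lemma}
\begin{proof}
For a root $\alpha$ put $X_0=X^\alpha\cap X^{-\alpha}=\bigcup_{x\perp\alpha}BU_x(R)$. No root cone contains both $\alpha$ and $-\alpha$, so
\[\HH_*(X,X_0)\cong\HH_*(X,X^\alpha)\oplus\HH_*(X,X^{-\alpha}).\]
By Theorem~\ref{thm:elim} for $I=R$, the map $\HH_i(X_0)\to\HH_i(X)$ is onto for $i\leq\ell-1$. Conjugation by $t_{\pm\alpha}(a)$ preserves $X_0$. As a map $X_0\to X$ it is homotopic to the inclusion, by the homotopy used in Lemma~\ref{lem:fold}. The group $\mathbb T$ of $\QQ$-points of the torus is generated by products of such elements, taken for one $\alpha$ at a time. Hence $\mathbb T$ acts trivially on $\HH_i(X)$ for $i\leq\ell-1$.

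Consider the $\mathbb T$-modules that are $\QQ$-vector spaces and have a finite filtration whose quotients are weight spaces for non-zero algebraic weights. This class is closed under kernels, cokernels and extensions. It contains $\widetilde\HH_i(U_C(R))$, by the Hochschild--Serre spectral sequence and the formula $\HH_j(R)=\bigwedge^j_\QQ R$ for $j\geq1$: the weights are non-empty sums of roots from $C$. By the Mayer--Vietoris sequence it contains $\widetilde\HH_i(X)$. A module in this class with trivial action is zero.
\end{proof}

\begin{proof}[Proof of the corollary]
Let $X\to Y_{\ell-2}\to\dots\to Y_0=B\E(\Phi,R)$ be the Moore--Postnikov tower. The fibre of $Y_j\to Y_{j-1}$ is the Eilenberg--MacLane space $K(\K_{j+1}(\Phi,R),j)$. By Theorem~\ref{thm:main} these fibrations are principal \cite[\S4.3]{Hat}, so they are classified by cohomology classes with constant coefficients.

The class of $Y_j\to Y_{j-1}$ extends to $Y_{j-1}^+$ and defines a fibration $Y'\to Y_{j-1}^+$ with the same fibre. The map $Y_j\to Y'$ is acyclic, being a pullback of an acyclic map. The group $\pi_1Y'$ is abelian and is a quotient of $\St(\Phi,R)$, so it is trivial. Thus $Y'=Y_j^+$. It follows that $Y_{\ell-2}^+\to Y_0^+$ has the same homotopy fibre as $Y_{\ell-2}\to Y_0$.

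The map $X\to Y_{\ell-2}$ is $(\ell-1)$-connected, and by the Hurewicz theorem so is $X^+\to Y_{\ell-2}^+$. The homotopy sequence of $Y_{\ell-2}^+\to Y_0^+$ now gives the stated exact sequence.

In particular, $\K_n^Q(\Phi,R)\cong\K_n(\Phi,R)$ whenever $2\leq n\leq\ell-1$ and $\widetilde\HH_i(X)=0$ for $i\leq n$. In case (1) this vanishing is Suslin's theorem \cite[\S7]{Su82} that $\widetilde\HH_i(X(\mathsf A_{m-1},R))=0$ for $m\geq2i+1$ and any ring $R$. In case (2) it is Lemma~\ref{lem:acyclic}.
\end{proof}

\subsection{Concluding remarks}
Two refinements known for $\K_2$ are not generalized here. First, \cite{LSV,Vor3} prove that $\mathrm{st}$ is a crossed module. Section~\ref{sec:action} provides an analogous action of $G(\cO)$ for local rings $\cO$, but we have not glued these actions over an arbitrary ring. Second, our groups are split, whereas \cite{Vor3} allows isotropic ones. Lemma~\ref{lem:label} would need a replacement in that setting, because the isotropic rank can grow on passing to the residue field.

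\end{document}
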